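\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\D}{\mathcal D}
\newcommand{\J}{\mathcal J}
\newcommand{\A}{\mathcal A}
\newcommand{\T}{{\mathsf T}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\GL}{GL}

\title[Stationary measures and Fisher information]
{Stationary measures on homogeneous spaces and Fisher information}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a connected almost simple real Lie group, $\Lambda$ a lattice
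in $G$, and $\mu$ a compactly supported Zariski dense probability measure
on $G$. Benoist and Quint proved that the Haar measure is the only
$\mu$-stationary probability measure on $G/\Lambda$ without atoms. We give
a short, self-contained proof of this theorem by Gaussian smoothing.
\end{abstract}

\maketitle

\section{Introduction}

This text derives the theorem of Benoist and Quint on stationary measures
from a monotonicity formula for Fisher information.

\subsection{Principal result and earlier work}
The statement to be proved is \cite[Th\'eor\`eme 1.1]{BQ1}.

\begin{thm}[Benoist--Quint]\label{main}
Consider a connected real Lie group $G$ with simple Lie algebra, a lattice
$\Lambda\subset G$, and the quotient $X=G/\Lambda$. Let $\mu$ be a
compactly supported Zariski dense probability measure on $G$. If a Borel
probability measure $\nu$ on $X$ is $\mu$-stationary and has no atoms,
then it is the Haar measure $m$.
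\end{thm}

Here \emph{Zariski dense} means that the group generated by $\supp\mu$ has
Zariski dense image in $\Ad(G)$, \emph{stationary} means that
$\nu=\int g_*\nu\,d\mu(g)$, and $m$ is the $G$-invariant probability
measure on $X$. The centre of $G$ may be infinite and $X$ may be
noncompact.

The original proof uses the exponential drift to produce invariance under
unipotent subgroups, and then applies Ratner's theorem. Other versions of
the drift argument are due to Benoist and Quint \cite{BQ2} and to Eskin
and Lindenstrauss \cite{EL}. B\'enard and He \cite{BH1,BH2} found a proof
of a different kind, in the line of the work of Bourgain, Furman,
Lindenstrauss and Mozes \cite{BFLM} on the torus. They obtain positive
dimension, increase it by means of discretized projection theorems, and
conclude with a spectral gap. Their work, which also gives effective
equidistribution, is the closest to ours. Proposition \ref{mono} below can
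be seen as a form of their subcritical estimate in which the losses are
summable over all scales, and this one inequality serves for all three of
their phases.

We use no theory of random matrix products, no recurrence estimate, no
leafwise measures, no projection theorem, no spectral gap, and not Ratner's
theorem. Besides basic Lie theory and measure theory, we need Brouwer's
theorem, the nonpositive curvature of the space of Euclidean norms, Hermite
expansions, and the inequalities of Morrey and Gronwall. We do not revisit
the corollaries of Theorem \ref{main} or its analogue for tori, which are
also in \cite{BQ1}.

Several of our tools are borrowed. That stationarity yields an entropy
inequality goes back to Furstenberg \cite{Fu}. The study of entropy scale
by scale follows Hochman \cite{Ho}, and Gaussian smoothing was applied to
stationary measures by Kittle \cite{Ki} and by Kittle and Kogler
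\cite{KK}. Lemmas \ref{bruijn} and \ref{stam} adapt de Bruijn's identity
and the argument of Stam and Blachman \cite{St,Bl}. Carlen, Lieb and Loss
\cite{CLL} used heat flow in a related way for Brascamp--Lieb inequalities.
The path in Chapter \ref{ch:mono} comes from the link between submodularity
and convexity \cite{Lo}. Proposition \ref{balanced} is an elementary
relative of the existence theorem for harmonic metrics \cite{Co}, and
Proposition \ref{korn} is a linearized form of the Kac--Bernstein
characterization of Gaussian laws.

\subsection{Strategy}
We perturb a point of law $\nu$ by a Gaussian vector of size $e^{-r}$ in
the Lie algebra, and denote by $J_r$ the normalized Fisher information
matrix of the result. It is close to $0$ where $\nu$ looks like Haar
measure at this scale, and close to the identity where $\nu$ looks like an
atom.

An element $g$ deforms the round Gaussian into an ellipsoidal one.
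Stationarity and Jensen's inequality say that, on average over $g$, this
deformation does not increase the entropy of the smoothed measure. Stam's
inequality bounds the change of entropy from below by a term involving only
$J$, plus a nonnegative defect. For a well chosen norm on the Lie algebra,
the average of the first term is a derivative with respect to $r$. Hence a
weighted mean $\J(r)$ of $J_r$ is increasing, up to a summable error, at a
rate which dominates the defect. As $\J$ is bounded, the defect is summable
over all scales.

A small defect forces the logarithm of the smoothed density to be close to
a quadratic polynomial with scalar Hessian. When we zoom in at a typical
point, the coefficients of this polynomial nearly solve a differential
equation with one source and one sink. They must converge to one of the
two, and convergence to the source would create an atom. Thus $\J(r)$ tends
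to $0$. Being nonnegative and almost increasing, it is then exponentially
small, which makes $\nu$ absolutely continuous.

\subsection{Structure of the paper}
Chapter \ref{ch:lin} contains the linear algebra and Chapter
\ref{ch:smooth} the calculus of Gaussian smoothing. Chapter \ref{ch:mono}
proves the monotonicity formula. Chapter \ref{ch:zoom} studies $\nu$ near a
typical point, and Chapter \ref{ch:end} concludes.

Throughout, $V$ is the Lie algebra of $G$, $d=\dim V\geq3$, and $\Gamma$ is
the semigroup generated by $\supp\mu$. It is Zariski dense, because the
Zariski closure of a semigroup of invertible matrices is a group. We write
$g$ for the map $\Ad(g)$, whose determinant is $1$. A $\Gamma$-invariant
subspace of $V$ is an ideal, so it is $0$ or $V$. The letter $C$ denotes
constants depending only on $G$, $\mu$ and fixed auxiliary choices. We
assume that $G$ is not compact, leaving the compact case to Lemma
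\ref{compact}.

\section{Euclidean structures on the Lie algebra}\label{ch:lin}

\emph{In this chapter we choose a norm on $V$ adapted to $\mu$ and
introduce the defect.}

\subsection{The commutant}
\emph{We first enlarge the support of $\mu$.}

Given a Euclidean structure on $V$, with transposition $g\mapsto g^\T$, set
\[
A_g=-\tfrac12\log(g^\T g).
\]
Replacing $\mu$ by $\frac1N\sum_{n=1}^N\mu^{*n}$ preserves the hypotheses
of Theorem \ref{main}.

\begin{lem}\label{commutant}
After such a replacement, the following holds for every Euclidean structure
on $V$: a symmetric endomorphism $T$ which commutes with $A_g$ for
$\mu$-a.e.\ $g$ is scalar.
\end{lem}

\begin{proof}
By Zariski density, the operators $T\mapsto gTg^{-1}$ span the same vector
space whether $g$ runs over $\Gamma$ or over $G$. Choose $N$ so that this
space is already spanned when $g$ runs over the support of the new measure.

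A symmetric $T$ commutes with $A_g$ if and only if $gTg^{-1}$ is symmetric.
If this holds for $\mu$-a.e.\ $g$, it holds on $\supp\mu$ by continuity and
on $G$ by linearity. The matrices $gTg^{-1}$ are then symmetric with a
fixed spectrum, so they are bounded. For $\ad v$ nilpotent, the polynomial
$t\mapsto e^{t\ad v}Te^{-t\ad v}$ is therefore constant. Since $G$ is not
compact, such $v$ span a nonzero ideal, which is $V$. The eigenspaces of
$T$ are thus ideals, and $T$ is scalar.
\end{proof}

We make this replacement once and for all.

\subsection{A balanced norm}
\emph{We now arrange that the deformations $A_g$ have mean zero.}

\begin{prop}\label{balanced}
There is a Euclidean structure on $V$ for which $\int A_g\,d\mu(g)=0$.
\end{prop}

\begin{proof}
The Euclidean structures with a given volume form are the positive definite
matrices $Q$ of determinant $1$. They form a complete simply connected
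manifold of nonpositive curvature \cite[Ch.~II.10]{BrH}, on which $G$ acts
isometrically by $Q\cdot g=g^\T Qg$. In such a manifold the distance
between two geodesics is a convex function of time, and the exponential
maps $\exp_Q$ do not decrease distances. In a $Q$-orthonormal basis we have
$\exp_Q^{-1}(Q\cdot g)=\log(g^\T g)$. So we are looking for a zero of the
continuous vector field
\[
v(Q)=\int\exp_Q^{-1}(Q\cdot g)\,d\mu(g).
\]

Let $o$ be the identity matrix and
$\Delta(Q)=(\int\dist(Q,Q\cdot g)^2d\mu)^{1/2}$. We claim that
$\Delta(Q)/\dist(o,Q)$ stays away from $0$ as $Q\to\infty$. Otherwise,
since $\Delta$ is convex, a limit of segments issued from $o$ gives a ray
$(e^{tS})_{t\geq0}$ on which $\Delta\leq\Delta(o)$. Here $S\neq0$ is
symmetric and traceless. By Fatou's lemma, for $\mu$-a.e.\ $g$ the matrices
$e^{tS/2}ge^{-tS/2}$ are bounded along a sequence $t\to\infty$. Then $g$
preserves the lowest eigenspace of $S$, which contradicts irreducibility.

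Put $t=\dist(o,Q)$ and $\rho=\max_{\supp\mu}\dist(o,o\cdot g)$. We have
\[
|\exp_Q^{-1}(o)-\exp_Q^{-1}(Q\cdot g)|\leq\dist(o,Q\cdot g)\leq t+\rho .
\]
Squaring and integrating gives
$2\langle\exp_Q^{-1}(o),v(Q)\rangle\geq\Delta(Q)^2-2\rho t-\rho^2$, which
is positive for large $t$. Thus $v$ points inwards on a large sphere, and
it has a zero by Brouwer's theorem.
\end{proof}

We fix this structure and a number $a>0$ such that $\|A_g\|\leq a$ on
$\supp\mu$.

\subsection{The defect}
\emph{We define a quadratic form on vector fields which, on gradients,
controls the distance to the fields $z\mapsto b+cz$.}

Let $\gamma$ be the standard Gaussian measure on $V$, and let $Z,W$ be
independent with law $\gamma$. For a symmetric matrix $B\geq0$, let $\Pi_B$
be the orthogonal projection onto $\ker B$ and set
\[
Z_B=e^{-B}Z+(1-e^{-2B})^{1/2}W .
\]
This vector has law $\gamma$, and $\Pi_BZ_B=\Pi_BZ$. With
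$t_+=\max(t,0)$ and $B_{g,s}=(A_g-s)_+$, define for $f\in L^2(\gamma;V)$
\begin{align*}
\D_B(f)&=\E\,\big|\Pi_Bf(Z)-\E(\Pi_Bf(Z)\mid Z_B)\big|^2,\\
\D(f)&=\int_G\int_{-a}^a\D_{B_{g,s}}(f)\,ds\,d\mu(g).
\end{align*}
These are bounded nonnegative quadratic forms. Let $\A$ be the space of
fields $z\mapsto b+cz$ with $b\in V$ and $c\in\R$.

\begin{prop}\label{korn}
For every smooth $U:V\to\R$ with $\nabla U\in L^2(\gamma;V)$,
\[
\dist_{L^2(\gamma)}(\nabla U,\A)^2\leq C\,\D(\nabla U).
\]
\end{prop}

\begin{proof}
Hermite expansion identifies $L^2(\gamma)$ isometrically with
$\bigoplus_{k\geq0}S^kV$. By Mehler's formula, conditioning on $Z_B$ acts
on $S^kV$ as $(e^{-B})^{\otimes k}$; see \cite[Ch.~4]{Ja}. The $k$-th
component $T_k\in V\otimes S^kV$ of $\nabla U$ is a multiple of
$\int\nabla U\otimes\nabla^k\gamma\,dz$, where $\gamma$ also denotes the
Gaussian density. Integration by parts shows that it is symmetric in all
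its $k+1$ indices. We have
\begin{align*}
\D_B(\nabla U)
&=\sum_{k\geq1}\big\langle\big(\Pi_B\otimes(1-(e^{-2B})^{\otimes k})\big)
T_k,T_k\big\rangle\\
&\geq\sum_{k\geq1}\big\langle\big(\Pi_B\otimes(1-e^{-2B})\otimes
1^{\otimes(k-1)}\big)T_k,T_k\big\rangle .
\end{align*}
Let $\mathcal Q$ be the form on $S^2V$ obtained by integrating
$\Pi_B\otimes(1-e^{-2B})$ over $B=B_{g,s}$. If $\mathcal Q(T)=0$, then
$\Pi_BTB=0$ for almost all $(g,s)$. Taking $s$ between two eigenvalues of
$A_g$, we see that $T$ commutes with $A_g$ for $\mu$-a.e.\ $g$. By Lemma
\ref{commutant}, $T$ is scalar. So $\mathcal Q$ controls the traceless part
of $T_1$.

The form $\mathcal Q\otimes1$ is positive definite on $S^3V$. Indeed a null
vector satisfies $T_{ijl}=t_l$ for $i=j$ and $T_{ijl}=0$ otherwise, and
choosing $i\neq l$ gives $t_l=T_{iil}=T_{ili}=0$. For $k\geq2$, the tensor
$T_k$ lies in $S^3V\otimes V^{\otimes(k-2)}$. The integral of the $k$-th
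term is therefore at least $|T_k|^2/C$, with $C$ independent of $k$.
\end{proof}

\section{Gaussian smoothing}\label{ch:smooth}

\emph{We transfer two classical facts about Gaussian noise from $\R^d$ to
$X$. The errors are powers of the size of the noise, and do not involve the
injectivity radius.}

\subsection{The smoothed measures}
\emph{We compute the derivatives of the smoothed density.}

For $v\in V$, let $D_v$ be the vector field of the flow
$y\mapsto\exp(tv)y$ on $X$. These fields preserve $m$ and identify each
tangent space with $V$; this defines $\nabla$ and $\dv$ on $X$. For
$M\in\GL(V)$ set
\[
\delta=|\det M|^{1/d},\qquad
\zeta_M(z)=\frac{z}{\sqrt{1+\delta|z|^2}},\qquad
\Phi_M(z)=\exp\big(M\zeta_M(z)\big).
\]
We only consider $M$ with $\|M\|\,\|M^{-1}\|\leq e^{2a}$ and $\delta$
small. The map $\zeta_M$ is a cutoff: it makes $\Phi_M$ a diffeomorphism
from $V$ onto a small neighbourhood of the identity. The law of $\Phi_M(Z)$
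depends only on $MM^\T$. Its density $k_M\in C_c^\infty(G)$ depends
smoothly on $M$ and is positive on $\Phi_M(V)$.

Let $x$ have law $\nu$ and be independent of $(Z,W)$. The point
$Y_M=\Phi_M(Z)x$ has the smooth density $p_M=k_M*\nu$ with respect to $m$,
which is positive on $\Phi_M(V)\supp\nu$. For a smooth function $h$ on $V$
whose derivatives all have polynomial growth, put
\[
\overline h(y)=\E(h(Z)\mid Y_M=y),
\]
with $\overline h=0$ where $p_M=0$. Then $p_M\overline h$ is also the
convolution of $\nu$ with a function in $C_c^\infty(G)$. So it is smooth,
and its derivatives of all orders are integrable. We define
\[
F_M=\overline{\zeta_M},\qquad J(M)=\E\big(F_M(Y_M)F_M(Y_M)^\T\big).
\]
Note that $|F_M|\leq\delta^{-1/2}$ everywhere and that $\tr J(M)\leq d$.

We regard functions on $X$ as random variables by evaluating them at $Y_M$,
and functions of $(x,z)$ by evaluating them at $(x,Z)$. A random variable
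is $O(\delta^\kappa)$ if its $L^q$ norm is at most $C_q\delta^\kappa$ for
every $q<\infty$.

\begin{lem}\label{calculus}
\begin{itemize}
\item[a)] $M^\T\nabla\log p_M=-F_M+O(\delta)$.
\item[b)] $F_M=O(1)$, and $D_{Mv}F_M=O(1)$ for $|v|\leq1$.
\item[c)] Along a smooth path $s\mapsto M$ such that
$R=M^{-1}\partial_sM$ has norm at most $1$, we have
$\partial_sp_M=-\dv(p_MMw)$ with $w=RF_M+O(\delta)$.
\end{itemize}
\end{lem}

\begin{proof}
We drop the index $M$. Call a function of $z$ \emph{small} if it and each
of its derivatives admit a bound $C\delta(1+|z|)^C$. The function
$\zeta(z)-z$ is small. The right logarithmic derivative of $\exp$ at $v$ is
$(e^{\ad v}-1)/\ad v$, and $|M\zeta|\leq C\delta^{1/2}$. Hence
\begin{equation}\label{dPhi}
(\partial_u\Phi)\,\Phi^{-1}=MP(z)u\quad(u\in V),\qquad
(\partial_s\Phi)\,\Phi^{-1}=M\big(Rz+\sigma(z)\big),
\end{equation}
where $P-1$, $P^{-1}-1$ and $\sigma$ are small.

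Fix $v$ and put $u(z)=P(z)^{-1}v$. For $\varphi\in C_c^\infty(X)$, the
derivative of $z\mapsto\varphi(\Phi(z)x)$ along $u(z)$ is
$(D_{Mv}\varphi)(\Phi(z)x)$. Gaussian integration by parts in
$\E(h(Z)D_{Mv}\varphi(Y))$ therefore gives
\[
D_{Mv}(p\,\overline h)=p\;\overline{\dv(hu)-h\langle u,z\rangle}.
\]
Conditional expectation contracts every $L^q$. So the choice $h=1$ gives
a), and taking for $h$ the coordinates of $\zeta$ then gives b).
Differentiating $\E\varphi(Y)$ in $s$ gives c), with
$w=\overline{Rz+\sigma}$.
\end{proof}

\subsection{Entropy}
\emph{The entropy of $p_M$ is not known to be finite when $X$ is
noncompact, so we truncate it.}

For $\theta\in C_c^\infty(0,\infty)$ with $0\leq\theta\leq1$, let $\psi$ be
the convex Lipschitz function such that $t\psi''(t)=\theta(t)$ and
$\psi(0)=\psi'(0)=0$. Set $H_\theta(M)=\int\psi(p_M)\,dm$. This replaces
$\int p_M\log p_M\,dm$, the opposite of the entropy.

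\begin{lem}\label{bruijn}
Along a path as in Lemma \ref{calculus}\,c), uniformly in $\theta$,
\[
\partial_sH_\theta(M)
=-\E\big(\theta(p_M)\langle F_M,RF_M\rangle\big)+O(\delta).
\]
\end{lem}

\begin{proof}
The path $s\mapsto p$ is $C^1$ with values in $L^1(m)$, so
\[
\partial_sH_\theta=-\int\psi'(p)\dv(pMw)\,dm
=\E\big(\theta(p)\langle M^\T\nabla\log p,w\rangle\big).
\]
To justify the integration by parts, note that the field $\psi'(p)pMw$ and
its first derivatives are integrable, and that $\int D_vh\,dm=0$ whenever
$h$ is smooth and $h,D_vh\in L^1(m)$. Now apply Lemma \ref{calculus}.
\end{proof}

\subsection{Adding noise}
\emph{Adding noise in some directions lowers the Fisher information in the
orthogonal directions, by at least the defect.}

When $M$ is the scalar $e^{-r}$, we write $\Phi_r$, $p_r$, $F_r$, $J_r$.
For $x\in\supp\nu$ we introduce the smooth vector field
\[
f_{r,x}(z)=F_r(\Phi_r(z)x)\qquad(z\in V).
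\]

\begin{lem}\label{stam}
For $0\leq B\leq2a$ and large $r$,
\[
\tr\big(\Pi_BJ(e^{B-r})\big)+\int_X\D_B(f_{r,x})\,d\nu(x)
\leq\tr(\Pi_BJ_r)+Ce^{-r/3}.
\]
\end{lem}

\begin{proof}
Put $M'=e^{B-r}$, $\Pi=\Pi_B$ and
\[
Y=\Phi_r(Z)x,\qquad Y'=\Phi_{M'}(Z_B)x,\qquad
Y''=\exp\big(e^{-r}(e^{2B}-1)^{1/2}W\big)Y.
\]
Let $F=F_r(Y)$, $F'=F_{M'}(Y')$ and $F''=F_{M'}(Y'')$. In a flat space and
without cutoff, $Y'$ and $Y''$ would be equal. We first check that
\begin{equation}\label{close}
\|F''-F'\|_{L^2}\leq Ce^{-r/3}.
\end{equation}
The event $|Z|+|W|>r$ has probability at most $Ce^{-r^2/10}$. As
$|F_{M'}|^2\leq e^r$, it can be ignored. Outside it, the
Campbell--Hausdorff formula gives $Y''=\Phi_{M'}(Z'')x$ with
$|Z''-Z_B|\leq Cr^3e^{-r}$. Morrey's inequality \cite[\S5.6.2]{Ev}, applied
to $h_x(z)=F_{M'}(\Phi_{M'}(z)x)$, states that
\[
|h_x(Z'')-h_x(Z_B)|\leq C|Z''-Z_B|^{1/2}
\Big(\int_{|z-Z_B|\leq1}|\nabla h_x(z)|^{2d}\,dz\Big)^{1/2d}.
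\]
By Fubini's theorem, the last integral has expectation at most
$C\,\E(e^{|Z|}|\nabla h_x(Z)|^{2d})$. This is bounded, by Lemma
\ref{calculus}\,b) and \eqref{dPhi}, and \eqref{close} follows.

Now $F''$ is a function of $(Y,W)$, and $W$ is independent of $(x,Z)$. So
$\E\langle\Pi F,F''\rangle=\E\langle\Pi\zeta_{e^{-r}}(Z),F''\rangle$. Using
\eqref{close} and $\Pi Z=\Pi Z_B$, we get
\[
\E\langle\Pi F,F'\rangle
=\E\langle\Pi\zeta_{M'}(Z_B),F'\rangle+O(e^{-r/3})
=\E|\Pi F'|^2+O(e^{-r/3}).
\]
Therefore
\[
\E|\Pi F-\Pi F'|^2=\E|\Pi F|^2-\E|\Pi F'|^2+O(e^{-r/3}).
\]
Since $F'$ is a function of $(x,Z_B)$, the left side is at least
$\int\D_B(f_{r,x})\,d\nu(x)$.
\end{proof}

\section{The monotonicity formula}\label{ch:mono}

\emph{This chapter is the centre of the proof. It combines stationarity
with the two preceding lemmas.}

For $s\in\R$, consider the symmetric matrix
\[
K(s)=\int(s-A_g)_+\,d\mu(g)-s_+ .
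\]
For $s\geq0$, Proposition \ref{balanced} gives
$K(s)=\int(A_g-s)_+\,d\mu(g)$. Hence $K$ is Lipschitz, nonnegative and
supported in $[-a,a]$, and for a.e.\ $s$
\begin{equation}\label{Kprime}
K'(s)=\int\Pi_{B_{g,s}}\,d\mu(g)-\mathbf 1_{s>0}.
\end{equation}
Moreover $\int K(s)\,ds=\frac12\int A_g^2\,d\mu$ is positive definite.
Indeed, if $A_gv=0$ for $\mu$-a.e.\ $g$, then $vv^\T$ is scalar by Lemma
\ref{commutant}, so $v=0$. For large $r$ we set
\[
\J(r)=\int_{-a}^a\tr\big(K(s)J_{r-s}\big)\,ds .
\]
This function is nonnegative, bounded and Lipschitz, with
$\J'(r)=\int\tr(K'(s)J_{r-s})\,ds$ almost everywhere.

\begin{prop}\label{mono}
For almost every large $r$,
\[
\J'(r)\geq\int_G\int_{-a}^a\int_X\D_{B_{g,s}}(f_{r-s,x})\,
d\nu(x)\,ds\,d\mu(g)-Ce^{-r/3}.
\]
\end{prop}

\begin{proof}
We have $\Phi_M(z)g=g\,\Phi_{g^{-1}M}(z)$ and $g^{-1}(g^{-1})^\T=e^{2A_g}$.
So stationarity reads $p_r=\int g_*p_{e^{A_g-r}}\,d\mu(g)$. Since $m$ is
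invariant, Jensen's inequality gives
\begin{equation}\label{jensen}
0\leq\int\big(H_\theta(e^{A_g-r})-H_\theta(e^{-r})\big)\,d\mu(g).
\end{equation}
We join $e^{-r}$ to $e^{A_g-r}$ in two stages. First we follow $e^{s-r}$,
with $s$ going from $0$ up to $a$; there $R=1$. Then we follow
\[
e^{\max(A_g,s)-r}=e^{B_{g,s}-(r-s)},
\]
with $s$ going from $a$ down to $-a$. This path is piecewise smooth, with
$R=\Pi_{B_{g,s}}$. Integrate Lemma \ref{bruijn} along both stages, insert
the result in \eqref{jensen}, and let $\theta$ tend to $1$ pointwise on
$(0,\infty)$. By dominated convergence,
\begin{align*}
0\leq{}&-\int_0^a\tr J_{r-s}\,ds\\
&+\int_G\int_{-a}^a\tr\big(\Pi_{B_{g,s}}J(e^{B_{g,s}-(r-s)})\big)\,
ds\,d\mu(g)+Ce^{-r}.
\end{align*}
Bound the second integrand by Lemma \ref{stam}, applied at $r-s$. By
\eqref{Kprime}, the terms involving $J_{r-s}$ add up to $\J'(r)$.
\end{proof}

\begin{cor}\label{summable}
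For a large enough $r_0$:
\begin{itemize}
\item[a)] $\int_{r_0}^\infty\int_X\D(f_{r,x})\,d\nu(x)\,dr<\infty$.
\item[b)] If $\int_r^{r+1}\tr J_t\,dt\to0$ as $r\to\infty$, then
$\int_{r_0}^\infty\tr J_r\,dr<\infty$.
\end{itemize}
\end{cor}

\begin{proof}
a) Integrate Proposition \ref{mono} in $r$ and use that $\J$ is bounded.

b) In this case $\J(r)\to0$. As $\J'(r)\geq-Ce^{-r/3}$, we get
$\J(r)\leq Ce^{-r/3}$, so $\J$ is integrable. The claim follows because
$K\geq0$ and $\int K(s)\,ds$ is positive definite.
\end{proof}

\section{Zooming in at a typical point}\label{ch:zoom}

\emph{We verify the hypothesis of Corollary \ref{summable}\,b). This is the
only chapter in which the absence of atoms is used.}

\begin{prop}\label{vanish}
We have $\int_r^{r+1}\tr J_t\,dt\to0$ as $r\to\infty$.
\end{prop}

The proof rests on two lemmas about the vector field
\[
\Theta(b,c)=\big((2c-1)b,\ 2c(c-1)\big)\qquad\text{on }V\times\R .
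\]

\subsection{An approximate differential equation}
\emph{The field $f_{r,x}$ stays close to $\A$, and moves there along
$\Theta$.}

\begin{lem}\label{approx}
For $\nu$-a.e.\ $x$, there are a $C^1$ path $\xi(r)=(b(r),c(r))$ and a
function $\eps\in L^2(r_0,\infty)$ such that, with $\ell_r(z)=b(r)+c(r)z$:
\begin{itemize}
\item[a)] $\|f_{r,x}-\ell_r\|_{L^2(\gamma)}\leq\eps(r)$;
\item[b)] $|\xi'-\Theta(\xi)|\leq C(1+|\xi|)(\eps+\eps^2)$;
\item[c)] $\liminf_{r\to\infty}|\xi(r)|<\infty$.
\end{itemize}
\end{lem}

\begin{proof}
Let $x\in\supp\nu$. The map $\Psi_r(z)=\Phi_r(z)x$ is a local
diffeomorphism from $V$ to $X$. Write $e^{U_r(z)}dz$ for the pullback of
$p_r\,m$. By \eqref{dPhi}, $U_r$ equals $\log p_r\circ\Psi_r+\log\det P$ up
to a constant in $z$. Lemma \ref{calculus}\,a) thus gives
\[
\nabla U_r=-f_{r,x}+O(e^{-r}).
\]
Apply Lemma \ref{calculus}\,c) with $R=-1$. In the moving chart $\Psi_r$ it
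becomes $\partial_re^{U_r}=-\dv(e^{U_r}\omega_r)$, where by \eqref{dPhi}
\[
\omega_r=(d\Psi_r)^{-1}\big(e^{-r}w\circ\Psi_r-\partial_r\Psi_r\big)
=z-f_{r,x}+O(e^{-r}).
\]
Equivalently,
\begin{equation}\label{pde}
-\partial_rU_r=\dv\omega_r+\langle\omega_r,\nabla U_r\rangle .
\end{equation}

Fix a nonzero function $\phi\geq0$ in $C_c^\infty(V)$, and let $\pi$ be the
orthogonal projection onto $\A$ in $L^2(\phi\,dz)$. It is also a bounded
projection of $L^2(\gamma;V)$ onto $\A$. Define $\ell_r=-\pi\nabla U_r$,
which is smooth in $r$. Let $\eps(r)$ be the sum of the $L^2(\gamma)$ norms
of
\[
f_{r,x}-\ell_r,\qquad \nabla U_r+\ell_r,\qquad \omega_r-(z-\ell_r).
\]
By Proposition \ref{korn} and the estimates above,
\[
\int\eps(r)^2\,d\nu(x)\leq C\int\D(f_{r,x})\,d\nu(x)+Ce^{-2r}.
\]
By Corollary \ref{summable}\,a), $\eps$ is square integrable for a.e.\ $x$.
This proves a). The integrals $\int|\xi(r)|^2d\nu(x)$ are bounded, so c)
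follows from Fatou's lemma.

By \eqref{pde},
$\partial_r\ell_r=\pi\nabla(\dv\omega_r+\langle\omega_r,\nabla U_r\rangle)$.
Moving the derivatives onto $\phi$ shows that the maps
$h\mapsto\pi\nabla\dv h$ and $h\mapsto\pi\nabla h$ are bounded for the
$L^1(\gamma)$ norm. We may therefore replace $\omega_r$ by $z-\ell_r$ and
$\nabla U_r$ by $-\ell_r$, at a cost of at most
$C(1+|\xi|)(\eps+\eps^2)$. What remains is
\[
-\nabla\big\langle(1-c)z-b,\ b+cz\big\rangle=(2c-1)b+2c(c-1)z,
\]
and this proves b).
\end{proof}

\subsection{The source and the sink}
\emph{A path which nearly follows $\Theta$ and does not escape must
converge.}

The next lemma is a simple instance of the theory of asymptotic
pseudotrajectories \cite{BeH}.

\begin{lem}\label{ode}
Let $\xi$ be a $C^1$ path such that
$|\xi'-\Theta(\xi)|\leq(1+|\xi|)\eta$, where $\int_r^{r+1}\eta\to0$ as
$r\to\infty$. If $\liminf|\xi|<\infty$, then $\xi$ converges to $(0,0)$ or
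to $(0,1)$.
\end{lem}

\begin{proof}
By Gronwall's lemma, as $r\to\infty$ the path $t\mapsto\xi(r+t)$ is
uniformly close to the orbit of $\xi(r)$ under $\Theta$, on bounded
intervals of positive or negative $t$, as long as this orbit stays in a
fixed compact set. So the set of cluster values of $\xi$, which is closed
and nonempty, is a union of orbits. An orbit with $c<1$ tends to $(0,0)$ as
$t\to+\infty$. An orbit with $c>0$ tends to $(0,1)$ as $t\to-\infty$. Hence
one of these two points is a cluster value.

At $(0,0)$, the differential of $\Theta$ is diagonal with eigenvalues $-1$
and $-2$. For small $\rho$, the forward flow preserves the ball of radius
$\rho$ about this point, and its time one map sends it into the ball of
radius $\rho/2$. So there is $r_\rho$ such that, if $r\geq r_\rho$ and
$|\xi(r)|\leq\rho$, then $|\xi(r+1)|\leq\rho$ and $|\xi|\leq2\rho$ on
$[r,r+1]$. If $(0,0)$ is a cluster value, induction shows that it is the
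limit.

At $(0,1)$ the eigenvalues are $1$ and $2$, and the same argument applies
backwards in time. If $\xi(r)$ is within $\rho$ of $(0,1)$, then $\xi$ is
within $2\rho$ of this point on all of $[r_\rho,r]$, for a suitable
$r_\rho$. If $(0,1)$ is a cluster value, we can take $r$ arbitrarily large,
so it is again the limit.
\end{proof}

\begin{proof}[Proof of Proposition \ref{vanish}]
By Lemmas \ref{approx} and \ref{ode}, for $\nu$-a.e.\ $x$ one of the two
quantities
\[
\alpha_n(x)=\int_n^{n+1}\|f_{t,x}\|^2_{L^2(\gamma)}\,dt,\qquad
\beta_n(x)=\int_n^{n+1}\|f_{t,x}-z\|^2_{L^2(\gamma)}\,dt
\]
tends to $0$ as the integer $n$ tends to infinity.

Suppose that $\beta_n\to0$ on a set of positive measure. By Egorov's
theorem the convergence is uniform on a set $E$ of positive measure. As
$\nu$ has no atoms, $E$ is not discrete. It therefore contains pairs $x$,
$x'=\exp(v)x$ with $v\neq0$ and $v\to0$. Choose $n$ with
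$1\leq e^n|v|<e$, and then $t\in[n,n+1]$ such that $f_{t,x}-z$ and
$f_{t,x'}-z$ both tend to $0$ in $L^2(\gamma)$ as $v\to0$. Put $u=e^tv$, so
that $1\leq|u|\leq e^2$. By the Campbell--Hausdorff formula, on the unit
ball we have $\Phi_t(z)x'=\Phi_t(h(z))x$, where $h(z)-z-u\to0$ in the $C^1$
norm. Thus $f_{t,x'}=f_{t,x}\circ h$ on this ball. In $L^2$, the left side
is close to $z$ and the right side is close to $z+u$, a contradiction.

Hence $\alpha_n\to0$ almost everywhere. By Lemma \ref{calculus}\,b), the
functions $\alpha_n$ are bounded in $L^2(\nu)$. So
$\int_n^{n+1}\tr J_t\,dt=\int\alpha_n\,d\nu$ tends to $0$.
\end{proof}

\section{Invariance of the stationary measure}\label{ch:end}

\emph{We show that $\nu$ has a density, and then that this density is
constant.}

\begin{prop}\label{ac}
The measure $\nu$ is absolutely continuous with respect to $m$.
\end{prop}

\begin{proof}
By Proposition \ref{vanish} and Corollary \ref{summable}\,b), $\tr J_r$ is
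integrable. Lemma \ref{bruijn} then gives a function $\eta(r)\to0$,
independent of $\theta$, such that
\[
H_\theta(e^{-r'})\leq H_\theta(e^{-r})+\eta(r)\qquad\text{for all }r'\geq r.
\]
Choose $\theta$ supported in $[n,3n]$ with $\int\theta(t)\,dt/t=1$, which
is possible as $\log3>1$. Then $(t-3n)_+\leq\psi(t)\leq(t-n)_+$. For
$h\in C_c(X)$ with $0\leq h\leq1$, we obtain
\[
\nu(h)=\lim_{r'\to\infty}\int h\,p_{r'}\,dm
\leq3n\,m(h)+\int(p_r-n)_+\,dm+\eta(r).
\]
The singular part of $\nu$ thus has mass at most
$\int(p_r-n)_+\,dm+\eta(r)$. Let $n\to\infty$, and then $r\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The compact case is Lemma \ref{compact} below. Otherwise, Proposition
\ref{ac} gives $\nu=p\,m$ with $p=\int g_*p\,d\mu(g)$. Equality then holds
in Jensen's inequality for the integral of the strictly convex function
$\sqrt{1+p^2}$. Hence $g_*p=p$ for $\mu$-a.e.\ $g$. The stabilizer $L$ of
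$p$ in $L^1(m)$ is a closed subgroup of $G$, so it contains $\Gamma$.

We finish with Mautner's argument. If $\Ad(\Gamma)$ were bounded, it would
preserve a Euclidean norm. So would $\Ad(G)$, and $G$ would be compact.
Thus there are $g_n\in\Gamma$ and $v_n\to0$ in $V$ such that $g_nv_n$
converges to some $v\neq0$. For every $t\in\R$,
\[
\|\exp(t\,g_nv_n)_*p-p\|_{L^1}=\|\exp(tv_n)_*p-p\|_{L^1}\longrightarrow0,
\]
so $\exp(tv)\in L$. The Lie algebra of $L$ is nonzero and
$\Gamma$-invariant, so it is $V$. Therefore $L=G$ and $\nu=m$.
\end{proof}

It remains to treat the compact case, which is classical.

\begin{lem}\label{compact}
Theorem \ref{main} holds when $G$ is compact.
\end{lem}

\begin{proof}
The closure of $\Gamma$ is a compact group. Its adjoint image is compact,
hence algebraic, hence equal to $\Ad(G)$. As $G$ is connected, $\Gamma$ is
dense in $G$. For $h\in C(X)$, the function $\varphi(g)=\int h(gx)\,d\nu(x)$
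satisfies $\varphi(g)=\int\varphi(gg')\,d\mu(g')$. The closed set where it
is maximal is stable under right multiplication by $\Gamma$, so it is $G$.
Thus $\nu$ is $G$-invariant.
\end{proof}

\end{document}
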